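# Mass gap up to the critical point for the fractional $\Phi^4$ model

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove exponential decay of correlations, uniformly in the ultraviolet and volume cutoffs, for the fractional $\Phi^4$ model in dimensions two and three. The result covers the full subcritical regime, every coupling constant and every mass above the critical one, and it gives the optimal rate. No bound on the susceptibility is assumed. Below the critical mass we prove long-range order, again uniformly in the cutoffs, so the range of masses cannot be enlarged. The main step is a differential inequality for the susceptibility whose constants do not depend on the lattice spacing. In the plane it rests on a Harnack-type estimate for the four-point function.

## 1 Introduction and main results

Let $d\in\{2,3\}$, $\sigma\in(d/2,2]$ and $\lambda>0$. We work on the torus $\Lambda=\Lambda_{\varepsilon,\ell}=\varepsilon\mathbb Z^d/\ell\mathbb Z^d$, with cutoffs

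$$\varepsilon\in(0,1],\qquad \ell\in2\varepsilon\mathbb N,\qquad \ell\geqslant4.\tag{1.1}$$

Integrals are taken against $\varepsilon^d$ times counting measure, and $|x|$ is the $\ell^\infty$ distance from $x$ to the origin of the torus. Let $\Delta_\varepsilon$ be the nearest neighbour Laplacian, $\mathcal A_\varepsilon=(I-\Delta_\varepsilon)^{\sigma/2}$ and $\mathcal K=\mathcal A_\varepsilon-I$. The fractional $\Phi^4_d$ measure with bare mass $r\in\mathbb R$ and external field $h\in\mathbb R^\Lambda$ is

$$\mu^{r,h}_{\varepsilon,\ell}(\mathrm d\phi)\propto\exp\Big(-\frac12\langle\phi,(\mathcal K+r)\phi\rangle-\frac\lambda4\int\phi^4+\langle h,\phi\rangle\Big)\mathrm d\phi.\tag{1.2}$$

Write $S_r(x)=\mu^{r,0}_{\varepsilon,\ell}(\phi(0)\phi(x))$. The susceptibility and the critical point of the lattice model are

$$\chi_{\varepsilon,\ell}(r):=\int S_r,\qquad r_c=r_c(\varepsilon,\lambda):=\inf\Big\{r:\sup_\ell\chi_{\varepsilon,\ell}(r)<\infty\Big\}.\tag{1.3}$$

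The definition of $r_c$ involves no uniformity in $\varepsilon$.

An observable is a bounded $C^1$ function of $\phi$ with bounded $L^2$ gradient. It is supported in $A\subset\Lambda$ if its gradient vanishes outside $A$. We set $\gamma=2$ if $d=3$, and fix any $\gamma>3$ if $d=2$. Constants may depend on $d,\sigma,\lambda,\gamma$, but not on $\varepsilon,\ell,r,h$.

**Theorem 1.1.** *The critical point $r_c$ is finite, and there is $c>0$ with the following property. Given $\tau>0$, put $a=c\min(1,\tau^\gamma)$. There is $C=C(\tau)$ such that, for all cutoffs (1.1), all $r\geqslant r_c+\tau$ and all $h$, the measure $\mu=\mu^{r,h}_{\varepsilon,\ell}$ satisfies*

$$|\mathrm{Cov}_\mu(F,G)|\leqslant C\,e^{-a\,\mathrm{dist}(A,B)}\,\mu(\|\nabla F\|_2^2)^{1/2}\,\mu(\|\nabla G\|_2^2)^{1/2}\tag{1.4}$$

*for all observables $F,G$ supported in arbitrary sets $A,B\subset\Lambda$.*

Duch and Gubinelli [DG26, Theorem 1.1] proved a bound of this form for $d=2$, $\sigma>4/3$, $h=0$ and small $\lambda$. Their bound has suprema of the gradients on the right, and its constant depends on the diameters of $A$ and $B$.

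The main technical result behind Theorem 1.1 is that the phase transition is sharp uniformly in the lattice spacing.

**Theorem 1.2.** *There are $C,\ell_0<\infty$ such that, for every $\tau>0$ and all cutoffs with $\ell\geqslant\ell_0$,*

$$\frac1{\tau+\ell^{-1/2}}\leqslant\chi_{\varepsilon,\ell}(r_c+\tau)\leqslant C(\tau^{-1}+\tau^{-\gamma}).\tag{1.5}$$

*The upper bound holds for all $\ell$. Moreover,*

$$\liminf_{\ell\to\infty}\ \inf_\varepsilon\ \ell^{-d}\chi_{\varepsilon,\ell}(r_c-\tau)\geqslant\frac\tau{3\lambda}.\tag{1.6}$$

The best rate in (1.4) is the decay rate of the two-point function. To state this, set $\chi^{(a)}_{\varepsilon,\ell}(r):=\int e^{a|x|}S_r(x)\,\mathrm dx$.

**Theorem 1.3.** *Let $a,K>0$. If $\sup_\ell\chi^{(a)}_{\varepsilon,\ell}(r)\leqslant K$, then (1.4) holds for all $\ell$ and $h$, with the same $a$ and with $C=C(a,K)$. Conversely, if (1.4) holds at $h=0$ for supports of diameter at most one, then $\chi^{(a')}_{\varepsilon,\ell}(r)\leqslant K(a,a',C)$ for $0\leqslant a'<a$.*

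Thus a family of bare masses $(r_\varepsilon)$ has a uniform mass gap **if and only if** $\inf_\varepsilon(r_\varepsilon-r_c)>0$.

Theorem 1.2 also shows that $r_c$ is a mass counterterm. At $h=0$ we have

$$\ell^{-d}\chi_{\varepsilon,\ell}\,\Big(\int f\Big)^2\leqslant\mu(\langle\phi,f\rangle^2)\leqslant\chi_{\varepsilon,\ell}\,\|f\|_2^2 .$$

If $r_\varepsilon-r_c\to+\infty$, the field tends to zero. If $r_\varepsilon-r_c\to-\infty$, the second moments are unbounded, which rules out tightness by the Lebowitz and Paley–Zygmund inequalities. Hence every renormalisation that gives a tight family with non-zero accumulation points satisfies $r_\varepsilon=r_c+O(1)$.

Finally, we specialise to the measures of [DG26]. These correspond to $r=1-3\lambda C_{\varepsilon,\ell}$, where $C_{\varepsilon,\ell}$ is the diagonal value of the kernel of $\mathcal A_\varepsilon^{-1}$ on $\Lambda$.

**Corollary 1.4.** *Let $d=2$, $\sigma\in(4/3,2]$ and $r=1-3\lambda C_{\varepsilon,\ell}$.*

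1. *For every $\lambda>0$ we have $\sup_{\varepsilon,\ell}|r-r_c|<\infty$.*
2. *For every $\theta\in(0,1)$ there are $\lambda_0,C>0$ such that (1.4) holds for all cutoffs and all $\lambda\leqslant\lambda_0$, whenever $\frac2\varepsilon\sinh\frac{\varepsilon a}2\leqslant\theta$. The rate of the free field corresponds to $\theta=1$.*
3. *There is $\lambda_c\in(0,\infty]$ with the following properties. If $\lambda<\lambda_c$, then (1.4) holds with uniform $a,C>0$ for all small $\varepsilon$ and large $\ell$. If $\lambda>\lambda_c$, then $\limsup_{\varepsilon\to0}\liminf_{\ell\to\infty}\ell^{-2}\chi_{\varepsilon,\ell}(r)>0$.*

**Proof idea.** We follow the susceptibility as the mass decreases. Write $\dot\chi=-\partial_r\chi$. The Aizenman–Graham inequality gives $\dot\chi\geqslant\chi^2/(1+3\lambda\|S\|_2^2)$, in which $\varepsilon$ does not appear. The infrared bound controls $\|S\|_2$ uniformly in $\varepsilon$ as soon as $\sigma>d/2$, so no perturbative counterterm has to be computed.

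For $d=3$ this forces $\chi$ to blow up within a short interval of masses once it is large. For $d=2$ it yields only $\dot\chi\geqslant c\chi$, which forces no blow-up. We therefore prove a second lower bound on $\dot\chi$, in terms of the $L^1$ modulus of continuity of $S$ (Proposition 2.5). This modulus is large whenever $\|S\|_2$ is large, and the two bounds together give $\dot\chi\geqslant c\chi^{4/3}/\log\chi$ in large volume.

The difficulty is that $\dot\chi$ involves the four-point function at two coinciding points, whereas the modulus of continuity is controlled by its values at separated points. We compare the two by representing the four-point function as a two-point function in a random potential. Stochastic localisation then transfers the decay of $S$ to general observables.

**Related literature.** For $\sigma=2$, Bauerschmidt and Dagallier [BD24] proved a logarithmic Sobolev inequality under the hypothesis that the susceptibility is bounded uniformly in both cutoffs. Under this hypothesis, [BDW25] obtained uniqueness of the invariant measure for $\Phi^4_2$, and Peroni and Weber [PW26] obtained ergodicity and a mass gap for $\Phi^4_3$, extending the weak-coupling result of [DHYZ25]. Peroni and Weber leave aside whether the threshold of this hypothesis is the critical point of the continuum theory. By Theorem 1.2, continuum limits with long-range order exist at every mass below that threshold.

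Sharpness at fixed lattice spacing goes back to [ABF87]. Long-range order for $\Phi^4_2$ and $\Phi^4_3$ at sufficiently low temperature was proved in [GJS75; FSS76]. For the fractional model in the full subcritical regime, see [DGR26].

Parametrising the theory by a renormalised mass and differentiating in the bare mass is an idea of [GJ74; MR76; Sok82]. Proposition 2.4 contains the inequalities of Lebowitz and of Aizenman and Graham [AG83]. The bound (2.11) is a Ginibre-type inequality of the kind used for the surface tension in [LPf81]. Lemmas 2.1 and 4.2 are forms of the Simon–Lieb argument [Sim80; Lie80]; compare also [DMPS26]. Section 6 is a weighted version of the gradient estimates of [BB21; BD24], and Appendix B starts from the Schwinger–Dyson argument of [BFS83]. The new ingredients are Proposition 2.5 and its use in Proposition 3.3.

**Comparison with [DG26].** Our proof relies on correlation inequalities for scalar fields. Unlike the method of [DG26], it does not cover vector models and gives no pathwise control of the dynamic. We do not expect $\gamma$ to be optimal, we do not prove that $\lambda_c<\infty$, and we do not study the pure phases below $r_c$.

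**Notation.** For $v\in\mathbb R^\Lambda$, let $S_v(x,y)$ and $Z_v$ be the two-point function and partition function of (1.2) with $h=0$ and with $r$ replaced by the multiplication operator $v$. Kernels are identified with operators, and inequalities between them are pointwise. A dot denotes $-\partial_r$. We often write $S=S_r$ and $\chi=\chi_{\varepsilon,\ell}(r)$.

## 2 Correlation inequalities

For $\sigma<2$ we have

$$\mathcal K=\frac{\sigma/2}{\Gamma(1-\sigma/2)}\int_0^\infty e^{-s}s^{-1-\sigma/2}(I-e^{s\Delta_\varepsilon})\,\mathrm ds.\tag{2.1}$$

Hence, for all $\sigma\leqslant2$, the operator $-\mathcal K$ generates a symmetric random walk and the model is ferromagnetic. By the Griffiths inequalities, $S_v$ is nonnegative and is nonincreasing in each matrix entry of $\mathcal K+v$.

The statements of this section are invariant under the substitution $\phi\mapsto\varepsilon^{d/2}\phi$, $\lambda\mapsto\varepsilon^{-d}\lambda$, which turns integrals into sums. We therefore prove them for counting measure.

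### 2.1 Random walk representation

Let $X$ be the walk generated by $-\mathcal K$, with local time $L_T$. The representation of [BFS82] reads

$$(S_vf)(x)=\int_0^\infty\boldsymbol E_x[\mathcal Z_v(L_T)f(X_T)]\,\mathrm dT,\qquad\mathcal Z_v(s):=e^{-\langle v,s\rangle-\lambda\langle s,s\rangle}\frac{Z_{v+2\lambda s}}{Z_v}.$$

In particular $\chi(r)\leqslant1/r$ for $r>0$, so $r_c\leqslant0$.

Since $\mathcal Z_v(s+s')=\mathcal Z_v(s)\mathcal Z_{v+2\lambda s}(s')$, the Markov property gives, for $f\geqslant0$,

$$\int_t^\infty\boldsymbol E_x[\mathcal Z_v(L_T)f(X_T)\mid\mathcal F_t]\,\mathrm dT=\mathcal Z_v(L_t)(S_{v+2\lambda L_t}f)(X_t)\leqslant\mathcal Z_v(L_t)(S_vf)(X_t).\tag{2.2}$$

Differentiating the logarithms of the partition functions, we also find

$$\log\frac{\mathcal Z_{v+V}(s)}{\mathcal Z_v(s)}=-\langle V,s\rangle+\lambda\int_0^1\sum_xs(x)\,(S_{v+2\lambda\theta s}-S_{v+V+2\lambda\theta s})(x,x)\,\mathrm d\theta.\tag{2.3}$$

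**Lemma 2.1.** *For $V\geqslant0$ we have $S_v\leqslant S_{v+V}+S_{v+V}VS_v$ and $S_v\leqslant S_{v+V}+S_vVS_{v+V}$.*

**Proof.** Insert the identity

$$1=e^{-\langle V,L_T\rangle}+\int_0^TV(X_t)e^{-\langle V,L_t\rangle}\mathrm dt$$

into the representation of $S_vf$, and apply (2.2) to the second term. By (2.3) and monotonicity, $e^{-\langle V,s\rangle}\mathcal Z_v(s)\leqslant\mathcal Z_{v+V}(s)$ for $s\geqslant0$. This gives the first inequality. The second is its transpose. □

We also need an inequality in the opposite direction.

**Lemma 2.2.** *Let $\kappa>0$ and suppose that $b:=\lambda\langle S_{r+\kappa},S_r\rangle\leqslant1/6$. Then $S_v\geqslant\frac\kappa2S_{v+\kappa}S_v$ for every $v\geqslant r$.*

**Proof.** For any $v'\geqslant r$, Lemma 2.1 gives $(S_{v'}-S_{v'+\kappa})(x,x)\leqslant\kappa b/\lambda$. Therefore, by (2.3),

$$\mathcal Z_{v+\kappa}(L_T)\leqslant e^{-\kappa(1-b)T}\mathcal Z_v(L_T).$$

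Let $f\geqslant0$ and $g=S_vf$. By the equality in (2.2), $g(x)\geqslant\boldsymbol E_x[\mathcal Z_v(L_T)(S_{v+2\lambda L_T}f)(X_T)]$ for every $T$. Averaging over an exponential time of rate $\kappa(1-b)$ gives

$$g(x)\geqslant\kappa(1-b)\int_0^\infty\boldsymbol E_x[\mathcal Z_{v+\kappa}(L_T)(S_{v+2\lambda L_T}f)(X_T)]\,\mathrm dT.$$

By Lemma 2.1,

$$(S_{v+2\lambda L_T}f)(X_T)\geqslant g(X_T)-2\lambda\int_0^TS_r(X_T,X_t)\,g(X_t)\,\mathrm dt.$$

The first term contributes $(S_{v+\kappa}g)(x)$ to the integral. In the second, integrate first over $T\geqslant t$ and use (2.2). This bounds its contribution by

$$2\lambda\int_0^\infty\boldsymbol E_x[\mathcal Z_{v+\kappa}(L_t)\,(S_{v+\kappa}S_r)(X_t,X_t)\,g(X_t)]\,\mathrm dt\leqslant2b\,(S_{v+\kappa}g)(x).$$

The claim follows because $(1-b)(1-2b)\geqslant1/2$. □

### 2.2 The four-point function and a random potential

Let $U$ be the fourth cumulant of the field under $\mu^{r,0}_{\varepsilon,\ell}$, and put

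$$u(x,z\,|\,y,w):=S(x,z)S(y,w)+\tfrac12U(x,y,z,w).\tag{2.4}$$

**Lemma 2.3.** *For all $y,w\in\Lambda$ there is a positive measure $\mathbb W_{y,w}$ on potentials $V\in[0,\infty)^\Lambda$, of total mass $S(y,w)$, such that for all $x,z,p\in\Lambda$,*

$$\mathbb W_{y,w}[S_{r+V}(x,z)]=u(x,z\,|\,y,w),\tag{2.5}$$

$$\mathbb W_{y,w}[V(p)\,S_{r+V}(x,z)]\leqslant3\lambda\,S(p,w)\,u(x,z\,|\,y,p).\tag{2.6}$$

**Proof.** Consider first a finite Ising ferromagnet in zero field, with two-point function $s$, and define $u$ as in (2.4). Let $s_{\mathcal C}$ be the two-point function after deleting a vertex set $\mathcal C$. It is zero if one of its arguments is deleted.

Let $\mathbf Z^{ik,jl}$ be the measure on pairs of random currents with sources $\{i\}\triangle\{k\}$ and $\{j\}\triangle\{l\}$, normalised to have mass $s(i,k)s(j,l)$. Write $\mathcal C_j$ for the cluster of $j$ in the sum of the two currents. The switching lemma gives the identities [Aiz82]

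$$u(i,k\,|\,j,l)=\mathbf Z^{ik,jl}[i\notin\mathcal C_j],\qquad\mathbf Z^{\varnothing,jl}[n\in\mathcal C_j]=s(j,n)s(n,l).\tag{2.7}$$

Fixing $\mathcal C_j$ and summing over the currents outside it, we get $u(i,k\,|\,j,l)=\mathbf Z^{\varnothing,jl}[s_{\mathcal C_j}(i,k)]$. Doing the same with $\mathcal C_i$, we get

$$\begin{aligned}\mathbf Z^{\varnothing,jl}[1_{n\in\mathcal C_j}\,s_{\mathcal C_j}(i,k)]&=\mathbf Z^{ik,jl}[i\notin\mathcal C_j,\ n\in\mathcal C_j]\\&=\mathbf Z^{ik,\varnothing}[s_{\mathcal C_i}(j,n)\,s_{\mathcal C_i}(n,l)]\leqslant s(n,l)\,u(i,k\,|\,j,n).\end{aligned}$$

We pass to the $\Phi^4$ model with the approximation of [SG73]. It states that, if $M$ is the sum of $N$ Ising spins with weight $e^{M^2/2N}$, then $N^{-3/4}M$ converges in law to the density proportional to $e^{-t^4/12}$. Moreover, for each $K$, the expectation of $\exp(KN^{-3/2}M^2)$ stays bounded.

Place a block of $N$ spins, with sum $M_x$, at each $x\in\Lambda$. Put $\eta=(3\lambda)^{-1/4}$ and $\phi^N(x)=\eta N^{-3/4}M_x$, and use the weight

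$$\exp\Big(\sum_x\frac{M_x^2}{2N}-\frac12\langle\phi^N,(\mathcal K+r)\phi^N\rangle\Big).$$

This is a ferromagnet for large $N$, and the moments of $\phi^N$ converge to those of $\phi$.

To a vertex set $\mathcal C$ with $n_x$ vertices in block $x$ we associate the potential $V(x)=\eta^{-2}N^{-1/2}n_x$. After deletion of $\mathcal C$, the two-point function of $\phi^N$ depends only on $V$. We call it $S^N_V$, and note that $S^N_V\leqslant S^N_0$. We have

$$\frac{M_x^2}{2N}=\frac{M_x^2}{2(N-n_x)}-\frac N{N-n_x}\,\frac{V(x)\phi^N(x)^2}2.$$

Applying the approximation to blocks of size $N-n_x$ shows that $S^N_V-S_{r+V}\to0$, uniformly for $V$ in bounded sets.

Let $\mathbb W^N_{y,w}$ be the sum, over $j$ in block $y$ and $l$ in block $w$, of the images of $\eta^2N^{-3/2}\mathbf Z^{\varnothing,jl}$ under $\mathcal C_j\mapsto V$. By permutation symmetry, for $n$ in block $p$, the sum of $s(n,l)$ over $l$ in block $w$ equals $\eta^{-2}N^{1/2}S^N_0(p,w)$. Summing the Ising relations over blocks therefore gives (2.5) and (2.6) at level $N$, with the constant $\eta^{-4}=3\lambda$.

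In the same way, (2.7) gives $\mathbb W^N_{y,w}[V(p)]=3\lambda S^N_0(y,p)S^N_0(p,w)$, so these measures are tight. Let $\mathbb W_{y,w}$ be a subsequential weak limit. The identity (2.5) passes to the limit because its integrands are uniformly bounded. For (2.6), replace $V(p)$ by $V(p)\wedge K$, pass to the limit, and let $K\to\infty$. □

### 2.3 Derivatives with respect to the mass

**Proposition 2.4.** *We have*

$$\frac{S*S}{1+3\lambda\|S\|_2^2}\leqslant\dot S\leqslant S*S,\tag{2.8}$$

$$0\leqslant-U(x,y,z,w)\leqslant6\lambda\int S(x,p)S(y,p)S(z,p)S(w,p)\,\mathrm dp.\tag{2.9}$$

**Proof.** By (2.5), $0\leqslant u(x,z\,|\,y,w)\leqslant S(x,z)S(y,w)$. Integrating $S\leqslant S_{r+V}+S_{r+V}VS$ against $\mathbb W_{y,w}$ gives

$$S(x,z)S(y,w)\leqslant u(x,z\,|\,y,w)+3\lambda\int u(x,p\,|\,y,p)\,S(p,z)S(p,w)\,\mathrm dp.$$

These bounds imply (2.9). For (2.8), set $z=w$, integrate over $w$, and use $\dot S(x,y)=\int u(x,w\,|\,y,w)\,\mathrm dw$. □

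**Proposition 2.5.** *If $\kappa>0$ and $\lambda\langle S_{r+\kappa},S\rangle\leqslant1/6$, then*

$$\dot\chi\geqslant\frac{\kappa\chi}6\int S_{r+\kappa}(z)\,\|S(\cdot-z)-S\|_1\,\mathrm dz.\tag{2.10}$$

**Proof.** Set $\Psi(z)=\iint u(x,z\,|\,y,0)\,\mathrm dx\,\mathrm dy$. By translation invariance, $\Psi(0)=\dot\chi$. The symmetry of $U$ gives

$$u(x,z\,|\,y,0)-u(x,0\,|\,y,z)=S(x-z)S(y)-S(x)S(y-z).$$

As $u\geqslant0$, it follows that $\int u(x,z\,|\,y,0)\,\mathrm dy\geqslant\chi\,(S(x-z)-S(x))_+$. Hence

$$\Psi(z)\geqslant\frac\chi2\|S(\cdot-z)-S\|_1.\tag{2.11}$$

It remains to bound an average of $\Psi$ by $\Psi(0)$. For $V\geqslant0$, put $f=S_{r+V}1$ and $g=\frac\kappa2S_{r+V+\kappa}f$. Lemma 2.2 says that $g\leqslant f$. By Lemma 2.1,

$$\frac\kappa2S_{r+\kappa}f\leqslant g+S_{r+\kappa}(Vg)\leqslant f+S_{r+\kappa}(Vf).$$

Evaluate this at the origin and integrate against $\mathbb W=\int\mathbb W_{y,0}\,\mathrm dy$. By Lemma 2.3, $\mathbb W[f(z)]=\Psi(z)$ and $\mathbb W[V(p)f(p)]\leqslant3\lambda S(p)\Psi(0)$. Thus

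$$\frac\kappa2\langle S_{r+\kappa},\Psi\rangle\leqslant\big(1+3\lambda\langle S_{r+\kappa},S\rangle\big)\Psi(0)\leqslant\frac32\dot\chi.$$

Together with (2.11), this proves (2.10). □

## 3 The susceptibility above the critical point

### 3.1 Infrared bound

Momenta $k$ range over $\frac{2\pi}\ell\mathbb Z^d\cap(-\pi/\varepsilon,\pi/\varepsilon]^d$. We repeatedly use the comparison

$$\ell^{-d}\sum_{k\neq0}g(|k|)\leqslant C\int_0^\infty g(\rho)\rho^{d-1}\mathrm d\rho,$$

valid for nonincreasing $g\geqslant0$. Put $\delta=2-d/\sigma>0$.

**Lemma 3.1.** *With constants depending only on $d$ and $\sigma$,*

$$0\leqslant\hat S(k)\leqslant\min\{\chi,\ C(|k|^{-2}+|k|^{-\sigma})\},\qquad\|S\|_2^2\leqslant C(\chi^\delta+\chi^2).\tag{3.1}$$

**Proof.** The infrared bound of [FSS76; FILS78] states that $\hat S(k)\leqslant1/\hat{\mathcal K}(k)$ for $k\neq0$, provided the interaction is reflection positive. This means that, for each reflection $\vartheta$ in hyperplanes between sites, the matrix $-\mathcal K(x,\vartheta y)$, indexed by one half of the torus, is positive semidefinite.

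For $\sigma=2$ this is immediate. For $\sigma<2$, the off-diagonal part of $-\mathcal K$ is a positive multiple of that of $\int_0^\infty s^{\sigma/2}(s+1-\Delta_\varepsilon)^{-1}\mathrm ds$. Each resolvent is the covariance of a nearest neighbour Gaussian ferromagnet, and is therefore reflection positive.

Since $\hat{\mathcal K}(k)\geqslant c\min(|k|^2,|k|^\sigma)$, the first bound follows. The second follows from Parseval's identity and $2\sigma>d$. □

**Lemma 3.2.** *The function $r\mapsto\chi(r)$ is a decreasing bijection from $\mathbb R$ onto $(0,\infty)$, and $1/\chi$ is $1$-Lipschitz. There is $C_0=C_0(d,\sigma)$ such that, with $\Theta_K:=C_0\lambda(K^\delta+K^2)$,*

$$\int_r^{r'}\chi\leqslant\log\frac{\chi(r)}{\chi(r')}+\Theta_K,\qquad\int_r^\infty\chi^{1+\alpha}\leqslant K^\alpha\Big(\frac1\alpha+\Theta_K\Big)\tag{3.2}$$

*whenever $\chi(r)\leqslant K$, $r'\geqslant r$ and $\alpha>0$.*

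**Proof.** By (2.8) and (3.1),

$$\chi^{-2}\leqslant1/\dot\chi\leqslant\chi^{-2}\big(1+C\lambda(\chi^\delta+\chi^2)\big).$$

This gives the first two claims. For (3.2), use $\chi$ as the variable of integration. □

### 3.2 A uniform differential inequality

**Proposition 3.3.** *If $\chi\leqslant\ell^d\log\ell$, then*

$$1/\dot\chi\leqslant3\lambda\ell^{-d}+C(\chi^{-2}+\chi^{-1-1/\gamma}).\tag{3.3}$$

**Proof.** Put $\mathcal B=\ell^{-d}\sum_{k\neq0}\hat S(k)^2$. Separating the zero mode in (2.8) gives

$$1/\dot\chi\leqslant3\lambda\ell^{-d}+(1+3\lambda\mathcal B)\chi^{-2}.\tag{3.4}$$

By (3.1), $\mathcal B\leqslant C$ if $\chi\leqslant e$, and $\mathcal B\leqslant C\chi^{1/2}$ if $d=3$ and $\chi\geqslant e$. In both cases (3.3) follows. From now on $d=2$ and $\chi\geqslant e$. The hypothesis then implies $\ell^{-2}\chi\leqslant\log\chi$.

*Choice of $\kappa$.* Let $M=C_1\log\chi$ with $C_1\geqslant2$, and define $\kappa$ by $\chi(r+\kappa)=1/M$. As $1/\chi$ is $1$-Lipschitz, $\kappa\geqslant M/2$. In Parseval's identity we use $\hat S_{r+\kappa}\leqslant1/M$ for $|k|\leqslant1$, and Cauchy–Schwarz for $|k|>1$. This gives

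$$\langle S_{r+\kappa},S\rangle\leqslant\frac1M\Big(\frac\chi{\ell^2}+C\int_0^1\min(\chi,\rho^{-2})\rho\,\mathrm d\rho\Big)+C\|S_{r+\kappa}\|_2\leqslant\frac C{C_1}+\frac C{C_1^{\delta/2}}.$$

Fix $C_1$ so large that Proposition 2.5 applies.

*Spreading of $S_{r+\kappa}$.* For a momentum $\xi$ with $1\leqslant|\xi|\leqslant2$, set

$$E(t)=\int(1-\cos\xi\cdot z)S_t(z)\,\mathrm dz=\chi(t)-\hat S_t(\xi).$$

By (3.1), $\hat S_t(\xi)\leqslant C_2$ for all $t$. Define $t_0$ by $\chi(t_0)=C_2+1$. Then $E(t_0)\geqslant1$ and $t_0<r+\kappa$. By (2.8), $\dot E(t)\leqslant\chi(t)^2-\hat S_t(\xi)^2\leqslant2\chi(t)E(t)$. Hence (3.2) gives

$$E(r+\kappa)\geqslant\exp\Big(-2\int_{t_0}^{r+\kappa}\chi\Big)\geqslant cM^{-2}.$$

*An improved infrared bound.* Let $0<|k|\leqslant1$, $n=\lceil1/|k|\rceil$ and $\xi=nk$, so that $1\leqslant|\xi|\leqslant2$. For every $z$,

$$(1-\cos\xi\cdot z)\,\hat S(k)\leqslant n\,|1-e^{ik\cdot z}|\,\hat S(k)\leqslant n\,\|S(\cdot-z)-S\|_1.$$

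Thus (2.10) yields $\dot\chi\geqslant\kappa\chi\hat S(k)E(r+\kappa)/(6n)$, and therefore

$$\hat S(k)\leqslant\frac\zeta{|k|},\qquad\zeta:=C\,\frac{\dot\chi\log\chi}\chi.$$

If $\zeta\geqslant\chi^{1/3}$, then $1/\dot\chi\leqslant C\chi^{-4/3}\log\chi$. Otherwise,

$$\mathcal B\leqslant C+C\int_0^1\min(\chi,\chi^{1/3}/\rho)^2\rho\,\mathrm d\rho\leqslant C\chi^{2/3}\log\chi,$$

and the last term of (3.4) is at most $C\chi^{-4/3}\log\chi$. Since $\gamma>3$, (3.3) holds in both cases. □

Integrating (3.3) with respect to $\chi$, we obtain, for all $r<r'$,

$$\ell^{-d}\chi(r)\geqslant\min\Big\{\log\ell,\ \frac{r'-r-\omega(\chi(r'))}{3\lambda}\Big\},\qquad\omega(s):=C(s^{-1}+s^{-1/\gamma}).\tag{3.5}$$

**Corollary 3.4.** *The critical point is finite, and the upper bound in (1.5) holds for all $\ell$. If $r<r_c$, then $\limsup_{\ell\to\infty}\ell^{-d}\chi_{\varepsilon,\ell}(r)>0$.*

**Proof.** By Lemma A.1, $\chi_{\varepsilon,\ell}\leqslant\chi_{\varepsilon,2\ell}$. Hence $\bar\chi:=\sup_\ell\chi_{\varepsilon,\ell}$ equals $\limsup_{\ell\to\infty}\chi_{\varepsilon,\ell}$. In (3.5), let $\ell\to\infty$ along a sequence for which $\chi(r')\to\bar\chi(r')$.

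If $r_c<r<r'$, the left-hand side tends to zero, so $r'-r\leqslant\omega(\bar\chi(r'))$. Thus $r_c>-\infty$ and $\tau\leqslant\omega(\bar\chi(r_c+\tau))$, which is the upper bound. If $r<r'<r_c$, then $\bar\chi(r')=\infty$, which gives the last claim. □

## 4 Exponential moments of the two-point function

Let $J_\varepsilon$ be the jump kernel of $-\mathcal K$ on $\varepsilon\mathbb Z^d$, and let $\hat a=\frac2\varepsilon\sinh\frac{\varepsilon a}2$. The function $\cosh(ax_1)$ is an eigenfunction of $\Delta_\varepsilon$ with eigenvalue $\hat a^2$. By (2.1),

$$j_\varepsilon(a):=\int_{\varepsilon\mathbb Z^d}(\cosh(ax_1)-1)J_\varepsilon(x)\,\mathrm dx=1-(1-\hat a^2)^{\sigma/2}\tag{4.1}$$

if $\sigma=2$ or $\hat a\leqslant1$. Otherwise $j_\varepsilon(a)=\infty$.

**Lemma 4.1.** *Suppose that $\chi(r)\leqslant K$ and $j_\varepsilon(a)Ke^{3\Theta_K}\leqslant\theta<1$. Then $\chi^{(a)}(r)\leqslant\chi(r)+C(K,\theta)\chi(r)^{3/2}$.*

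**Proof.** Let $D(r)=\int(\cosh(a|x_1|)-1)S_r(x)\,\mathrm dx$, where $|x_1|$ is the distance to zero on the circle. We have

$$\cosh(a|x_1+y_1|)+\cosh(a|x_1-y_1|)\leqslant2\cosh(a|x_1|)\cosh(a|y_1|).$$

Since $S$ is even, (2.8) gives $\dot D\leqslant(\chi+D)^2-\chi^2$, that is, $\partial_r(1/D)\leqslant2\chi/D+1$. By Grönwall's inequality and (3.2), for $r'>r$,

$$\frac{\chi(r')^2}{D(r')}\leqslant e^{2\Theta_K}\Big(\frac{\chi(r)^2}{D(r)}+K(1+\Theta_K)\Big).$$

Let $r'\to\infty$ at fixed cutoffs. Rescaling the field by $\sqrt{r'}$ and expanding the density gives $S_{r'}=I/r'-\mathcal K/r'^2+O(r'^{-3})$. The limit of the left-hand side is therefore at least $1/j_\varepsilon(a)$. Using the hypothesis, we obtain $D(r)\leqslant\chi(r)^2/(K(1-\theta))$.

Finally, $e^t-1\leqslant2(\cosh t-1)+\sqrt{2(\cosh t-1)}$ for $t\geqslant0$. Summing over the coordinates and using Cauchy–Schwarz, we get $\chi^{(a)}\leqslant\chi+2dD+\sqrt{2d\chi D}$. □

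Near the critical point, the next lemma gives a better rate.

**Lemma 4.2.** *There are $c,C>0$ such that $\chi^{(a)}\leqslant C(1+\chi)$ whenever $r\geqslant r_c-\frac12$ and $0<a\leqslant c/(1+\chi)$.*

**Proof.** The norm $\|f\|_{(a)}=\int e^{a|x|}|f(x)|\,\mathrm dx$ is submultiplicative under convolution. By Corollary 3.4 and Lemma 4.1, if $c$ is small, then

$$\int(1+|z|)e^{a|z|}S_{r+1}(z)\,\mathrm dz\leqslant C.$$

For $R>0$ let $V_R=1_{\{|x|\geqslant R\}}$. Apply Lemma 2.1 to the pairs $(r+V_R,r+1)$ and $(r,r+V_R)$. This gives

$$S_{r+V_R}(0,\cdot)\leqslant Q_R:=S_{r+1}+((1-V_R)S)*S_{r+1},\qquad S\leqslant Q_R+(V_RQ_R)*S.$$

For $R\leqslant1/a$ we have $\|Q_R\|_{(a)}\leqslant C(1+\chi)$. The set of $R$ with $|x|<R\leqslant|x+z|$ has length at most $|z|$, so

$$a\int_0^{1/a}\|V_RQ_R\|_{(a)}\,\mathrm dR\leqslant a(1+e\chi)\int|z|e^{a|z|}S_{r+1}(z)\,\mathrm dz\leqslant\frac12$$

for small $c$. Choose $R\leqslant1/a$ with $\|V_RQ_R\|_{(a)}\leqslant\frac12$. Then $\chi^{(a)}\leqslant C(1+\chi)+\frac12\chi^{(a)}$, and $\chi^{(a)}$ is finite because the torus is finite. □

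## 5 Long-range order

**Proof of Theorem 1.2.** The upper bound is contained in Corollary 3.4. We claim that there is $\ell_0$, independent of $\varepsilon$, such that

$$\chi_{\varepsilon,\ell}(r_c)\geqslant\sqrt\ell\qquad\text{for }\ell\geqslant\ell_0.\tag{5.1}$$

The lower bound in (1.5) then follows because $1/\chi$ is $1$-Lipschitz, and (1.6) follows from (3.5) with $r'=r_c$.

Write $\chi_\ell=\chi_{\varepsilon,\ell}$. By Lemmas A.1 and 4.2, at any mass $r\geqslant r_c-\frac12$,

$$\chi_{2\ell}\leqslant\sqrt{2\ell}\quad\Longrightarrow\quad\chi_{2\ell}-\chi_\ell\leqslant C\sqrt\ell\,e^{-c\sqrt\ell}.\tag{5.2}$$

Choose $\ell_0$ so that the last expression is less than $\sqrt{2\ell}-\sqrt\ell$ for $\ell\geqslant\ell_0$.

Suppose that (5.1) fails. Then $\chi_\ell(r)\leqslant\sqrt\ell$ for some $\ell\geqslant\ell_0$ and some $r\in(r_c-\frac12,r_c)$. By (5.2), there is no $r'\geqslant r$ with $\chi_{2\ell}(r')=\sqrt{2\ell}$. By continuity, $\chi_{2\ell}(r)<\sqrt{2\ell}$. Iterating, and summing the increments in (5.2), we find $K:=\sup_n\chi_{2^n\ell}(r)<\infty$.

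At fixed $\varepsilon$ and for constant $h>0$, the pressure difference

$$P(h)=\lim_{\ell'\to\infty}\ell'^{-d}\log\mu^{r,0}_{\varepsilon,\ell'}\big(e^{h\int\phi}\big)$$

exists, by the standard theory of superstable spin systems [LP76]. By the correlation inequality (6.1) quoted below, the expression under the limit has second derivative at most $\chi_{\ell'}(r)$. Taking $\ell'=2^n\ell$ gives $P(h)\leqslant Kh^2/2$.

On the other hand, $t\mapsto\cosh\sqrt t$ is convex, so $\mu^{r,0}_{\varepsilon,\ell'}(e^{h\int\phi})\geqslant\cosh\big(h\sqrt{\ell'^d\chi_{\ell'}(r)}\big)$. By the last claim of Corollary 3.4, $P(h)\geqslant mh$ for some $m>0$ independent of $h$. The two bounds contradict each other for small $h$. □

## 6 Proof of the mass gap

We use the inequality of Ding, Song and Sun [DSS23], in the form given for ferromagnetic $\Phi^4$ measures in [BD24, Section 2]. For every $r\in\mathbb R$ and $h\in\mathbb R^\Lambda$,

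$$0\leqslant\mathrm{Cov}_{\mu^{r,h}_{\varepsilon,\ell}}(\phi(x),\phi(y))\leqslant S_r(x-y).\tag{6.1}$$

**Lemma 6.1.** *Suppose that $\chi(r)\leqslant K$, and that $\chi^{(a)}(r')\leqslant\chi(r')+K\chi(r')^{3/2}$ for all $r'\geqslant r$. Then (1.4) holds for every $h$, with $C$ depending only on $K$ and an upper bound for $\Theta_K$.*

**Proof.** We use stochastic localisation [Eld13]. Let $\phi$ have law $\mu=\mu^{r,h}_{\varepsilon,\ell}$, let $W$ be an independent Brownian motion in $L^2(\Lambda)$, and put $Y_t=t\phi+W_t$. The conditional law of $\phi$ given $(Y_s)_{s\leqslant t}$ is $\mu_t=\mu^{r+t,h+Y_t}_{\varepsilon,\ell}$. For $f$ of polynomial growth,

$$\mathrm d\mu_t(f)=\langle\mathrm{Cov}_{\mu_t}(f,\phi),\mathrm d\tilde W_t\rangle,$$

where $\tilde W$ is the innovation Brownian motion. Since $Y_t/t\to\phi$, the martingale $\mu_t(f)$ converges to $f(\phi)$ in every $L^p$, $p<\infty$. With $g^F_t=\mathrm{Cov}_{\mu_t}(F,\phi)$, Itô's isometry gives

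$$\mathrm{Cov}_\mu(F,G)=\int_0^\infty\mathbb E\langle g^F_t,g^G_t\rangle\,\mathrm dt.\tag{6.2}$$

Let $\Sigma_t$ be the covariance operator of $\mu_t$. By Itô's product rule, $g^F_t+\int_0^t\Sigma_sg^F_s\,\mathrm ds$ is a martingale, and it has moments of all orders. If $H$ denotes the action of $\mu$, integration by parts gives

$$Tg^F_T=\mu_T(\nabla F)-\mathrm{Cov}_{\mu_T}(F,\nabla H)\longrightarrow\nabla F(\phi)\qquad\text{in }L^2\text{ as }T\to\infty.$$

Let $\rho\colon\Lambda\to\mathbb R$ be $a$-Lipschitz. By (6.1) and Schur's test, $\|e^\rho\Sigma_te^{-\rho}\|_{L^2\to L^2}\leqslant\chi^{(a)}(r+t)$. Apply Itô's formula to $\|e^\rho g_t^F\|_2^2$ and drop the nonnegative quadratic variation. Using the hypothesis and (3.2), we get for $t<T$

$$\mathbb E\|e^\rho g^F_t\|_2^2\leqslant\exp\Big(2\int_{r+t}^{r+T}\chi^{(a)}\Big)\,\mathbb E\|e^\rho g^F_T\|_2^2\leqslant C\,\frac{\chi(r+t)^2}{\chi(r+T)^2}\,\mathbb E\|e^\rho g^F_T\|_2^2.$$

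As $1/\chi(r+T)\leqslant1/\chi(r)+T$, letting $T\to\infty$ yields

$$\mathbb E\|e^\rho g^F_t\|_2^2\leqslant C\chi(r+t)^2\,\mu(\|e^\rho\nabla F\|_2^2).$$

The same bound holds for $G$ with the weight $e^{-\rho}$. By (6.2), Cauchy–Schwarz and (3.2),

$$|\mathrm{Cov}_\mu(F,G)|\leqslant C\,\mu(\|e^\rho\nabla F\|_2^2)^{1/2}\,\mu(\|e^{-\rho}\nabla G\|_2^2)^{1/2}.$$

Take $\rho=a\,\mathrm{dist}(\cdot,A)$. □

**Proof of Theorem 1.3.** We first show that $j_\varepsilon(a)<\infty$. Deleting all couplings except the one between $0$ and $x$, the Griffiths inequalities give $S_r(x)\geqslant c(\varepsilon,r)J_\varepsilon(x)$ for $0<|x|<\ell/2$, uniformly in $\ell$. Letting $\ell\to\infty$ in the hypothesis proves finiteness. By (4.1), it follows that $j_\varepsilon(a)\leqslant\max\{1,4\sinh^2(a/2)\}$, a bound independent of $\varepsilon$.

By Lemma 4.1, there is therefore $K_0=K_0(a)>0$ such that $\chi^{(a)}(r')\leqslant\chi(r')+C\chi(r')^{3/2}$ whenever $\chi(r')\leqslant K_0$. For the remaining $r'\geqslant r$, monotonicity gives $\chi^{(a)}(r')\leqslant K\leqslant KK_0^{-3/2}\chi(r')^{3/2}$. Lemma 6.1 now proves (1.4).

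For the converse, partition $\Lambda$ into boxes of diameter at most one and volume bounded below. By truncation, (1.4) applies to $F=\int_Q\phi$ and $G=\int_{Q'}\phi$ for any two boxes. Thus $\int_Q\int_{Q'}S\leqslant Ce^{-a\,\mathrm{dist}(Q,Q')}$. Multiply by $e^{a'\mathrm{dist}(Q,Q')}$ and sum over $Q'$. □

**Proof of Theorem 1.1.** By Corollary 3.4, $r_c$ is finite and $\chi(r)\leqslant C(1+\tau^{-\gamma})$ for all cutoffs. For $a=c\min(1,\tau^\gamma)$, Lemma 4.2 gives $\chi^{(a)}(r)\leqslant C(1+\tau^{-\gamma})$. Theorem 1.3 completes the proof. □

## Appendix A Comparison of tori

Here we compare a torus with its double covers. The use of log-supermodularity for graph covers is in the spirit of [Ruo12].

**Lemma A.1.** *Let $S^{2\ell}$ be the two-point function on $\Lambda_{\varepsilon,2\ell}$. At every mass,*

$$0\leqslant\chi_{\varepsilon,2\ell}-\chi_{\varepsilon,\ell}\leqslant2d\int_{|x|\geqslant\ell/2}S^{2\ell}(x)\,\mathrm dx.$$

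**Proof.** Let $\mathbb T'$ be a rectangular lattice torus with period $2\ell$ in direction $i$. Let $\iota$ be the translation by $\ell$ in that direction, and $\mathbb T=\mathbb T'/\iota$. We identify $\mathbb T$ with $\{-\ell/2\leqslant x_i<\ell/2\}$. We claim that the two-point functions $S'$ and $S$ of these tori satisfy

$$S'(x)-S'(\iota x)\leqslant S(x)\leqslant S'(x)+S'(\iota x).\tag{A.1}$$

Given (A.1), the two susceptibilities satisfy $0\leqslant\chi'-\chi\leqslant2\int_{|x_i|\geqslant\ell/2}S'$. Fold the $d$ directions one after another. By the upper bound in (A.1), each intermediate two-point function is bounded by the periodisation of $S^{2\ell}$ in the directions already folded. The lemma follows.

To prove (A.1), normalise as in Section 2. For $x\in\mathbb T$ put

$$t_x=\frac{\phi(x)+\phi(\iota x)}{\sqrt2},\qquad q_x=\frac{\phi(x)-\phi(\iota x)}{\sqrt2}.$$

The action on $\mathbb T'$ becomes

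$$\frac12\langle t,(\mathcal K^++r)t\rangle+\frac12\langle q,(\mathcal K^-+r)q\rangle+\frac\lambda8\sum_x(t_x^4+6t_x^2q_x^2+q_x^4),$$

where $\mathcal K^\pm(x,y)=\mathcal K(x,y)\pm\mathcal K(x,\iota y)$. Replacing $\mathcal K^-$ by $\mathcal K^+$ gives the law $\mathbb P$ of two independent copies of the model on $\mathbb T$, written in the same rotated variables.

For $\rho\in[0,\infty)^{\mathbb T}$ define the Ising partition functions

$$I^\pm(\rho)=\sum_{s\in\{\pm1\}^{\mathbb T}}e^{-\frac12\langle s\rho,\mathcal K^\pm s\rho\rangle},$$

and write $\langle\cdot\rangle^\pm_\rho$ for the associated expectations. We have $\mathcal K^-(x,x)\geqslant\mathcal K^+(x,x)$, and $|\mathcal K^-(x,y)|\leqslant-\mathcal K^+(x,y)$ for $x\neq y$. Ginibre's comparison inequality gives $|\langle s_xs_y\rangle^-_\rho|\leqslant\langle s_xs_y\rangle^+_\rho$. Differentiating in $\rho_x$, we see that $\mathcal R:=I^-/I^+$ is nonincreasing.

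By the Griffiths inequalities, $\partial_{\rho_x}\partial_{\rho_y}\log I^+\geqslant0$ for $x\neq y$, and $f(\rho):=\rho_0\rho_x\langle s_0s_x\rangle^+_\rho$ is nondecreasing. In particular, the law of $(|t|,-|q|)$ under $\mathbb P$ satisfies the FKG lattice condition. Since $\mathbb Ef(|t|)=\mathbb Ef(|q|)=S(x)$, the FKG inequality gives

$$S'(x)+S'(\iota x)=\frac{\mathbb E[f(|t|)\mathcal R(|q|)]}{\mathbb E\mathcal R(|q|)}\geqslant S(x),\qquad S'(x)-S'(\iota x)\leqslant\frac{\mathbb E[f(|q|)\mathcal R(|q|)]}{\mathbb E\mathcal R(|q|)}\leqslant S(x).$$

This proves (A.1). □

## Appendix B The Wick-ordering regime

**Proof of Corollary 1.4.** Define $r_1$ by $\chi(r_1)=1$, and work at this mass. Up to (B.1), constants depend only on $\sigma$. Since $3\sigma/2>2$, the Hausdorff–Young inequality and (3.1) give $\|S\|_2+\|S\|_3\leqslant C$.

Put $U_0(x)=U(x,x,x,0)$ and $\nu=r_1-1+3\lambda S(0)$. Integration by parts gives

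$$\mathcal A_\varepsilon S=\delta_0-\nu S-\lambda U_0,$$

where $\delta_0=\varepsilon^{-2}1_{\{0\}}$. By (2.9) and Young's inequality, $\|U_0\|_1+\|U_0\|_2\leqslant C\lambda$. Integrating the equation gives $|\nu|\leqslant C\lambda^2$. The kernel of $\mathcal A_\varepsilon^{-1}$ is bounded in $L^2$, so applying $\mathcal A_\varepsilon^{-1}$ and evaluating at zero gives $|S(0)-C_{\varepsilon,\ell}|\leqslant C\lambda^2$. Hence

$$|r_1-(1-3\lambda C_{\varepsilon,\ell})|\leqslant C(\lambda^2+\lambda^3).\tag{B.1}$$

Let $C_\varepsilon$ be the infinite-volume Wick constant. Then $C_{\varepsilon,\ell}$ is a Riemann sum for $C_\varepsilon$, and the integrand has gradient $O((1+|k|)^{-\sigma-1})$. Thus $|C_{\varepsilon,\ell}-C_\varepsilon|\leqslant C/\ell$. By Theorem 1.2, $r_c\leqslant r_1\leqslant r_c+C$ for large $\ell$. This proves part 1.

For small $\lambda$, (B.1) and Lemma 3.2 give $\chi(r)\leqslant K:=(1-C\lambda^2)^{-1}$. If $\hat a\leqslant\theta$, then $j_\varepsilon(a)\leqslant1-(1-\theta^2)^{\sigma/2}<1$. Since $Ke^{3\Theta_K}\to1$ as $\lambda\to0$, Lemmas 4.1 and 6.1 prove part 2.

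For part 3, set

$$\tau_\varepsilon(\lambda)=1-3\lambda C_\varepsilon-r_c(\varepsilon,\lambda),\qquad\tau(\lambda)=\liminf_{\varepsilon\to0}\tau_\varepsilon(\lambda),\qquad\lambda_c=\inf\{\lambda:\tau(\lambda)\leqslant0\}.$$

For small $\lambda$ we have $\chi(r)\leqslant2$, so $\tau(\lambda)\geqslant\frac12$ by (1.5). Hence $\lambda_c>0$.

Let $s>1$ and $\lambda'=s^{2\sigma-2}\lambda$. Consider the model with spacing $\varepsilon/s$, coupling $\lambda'$ and quadratic form $\mathcal A_{\varepsilon/s}-3\lambda'C_{\varepsilon/s}-t$. The substitution $\phi(x)=s^{1-\sigma/2}\psi(sx)$ turns it into the model with spacing $\varepsilon$, coupling $\lambda$ and quadratic form

$$\mathcal A^{(s)}_\varepsilon-3\lambda C^{(s)}_\varepsilon-s^{-\sigma}t,\qquad\mathcal A^{(s)}_\varepsilon:=(s^{-2}-\Delta_\varepsilon)^{\sigma/2},$$

where $C^{(s)}_\varepsilon$ is the Wick constant of $\mathcal A^{(s)}_\varepsilon$. The operator

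$$\mathcal A_\varepsilon-\mathcal A^{(s)}_\varepsilon=\frac\sigma2\int_{s^{-2}}^1(\theta-\Delta_\varepsilon)^{\sigma/2-1}\mathrm d\theta$$

has a nonnegative kernel, and $C^{(s)}_\varepsilon-C_\varepsilon\geqslant c_s>0$ uniformly in $\varepsilon$. The Griffiths inequalities therefore give

$$\tau_{\varepsilon/s}(\lambda')\leqslant s^\sigma(\tau_\varepsilon(\lambda)-3\lambda c_s).$$

It follows that $\tau(\lambda)<0$ for all $\lambda>\lambda_c$, while $\tau(\lambda)>0$ for $\lambda<\lambda_c$ by definition. Part 3 now follows from Theorem 1.1 and (1.6). □
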